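\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\D}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\bk}{\mathbf k}
\newcommand{\pol}{\mathsf e}
\newcommand{\cc}{\mathrm{c.c.}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\ls}{\lesssim}
\newcommand{\nn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\sP}{\mathsf P}
\newcommand{\ua}{\underline a}
\newcommand{\uu}{\underline u}

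\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\title{Validity of the Paraxial Zakharov Equations\\ for Laser Propagation in a Plasma}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Colin and M\'etivier proved that the paraxial Zakharov system is ill-posed for periodic fields, and Dumas, Lu and Texier proved that it is an unstable approximation of the two-fluid Euler--Maxwell equations. We show that it is nevertheless the limit of these equations, for beams which are analytic in the transverse variables and of Gevrey class $2$ along the axis. The data are irrotational, are prepared at leading order only, and need not vanish at infinity. For this class of data, the two regularity indices and the time of validity are optimal.
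\end{abstract}

\tableofcontents

\section{Introduction}

In inertial fusion experiments, a laser pulse crosses a plasma over a very large number of wavelengths. The two-fluid Euler--Maxwell equations describe this propagation, but their solutions oscillate too fast to be computed, and simulations rely on envelope equations. The basic one is the paraxial Zakharov system
\begin{equation}\label{Z0}
\left\{\begin{aligned}
&i(\D_T+\D_Z)A+\Delta_XA=nA,\\
&(\D_T^2-\Delta_X)n=\Delta_X|A|^2,
\end{aligned}\right.
\end{equation}
where $Z\in\RR$ runs along the beam and $X\in\RR^2$ across it. The question studied here is whether, and for which beams, this model describes the solutions of the equations that it replaces.

For fields vanishing at infinity, \eqref{Z0} is locally well posed in Sobolev spaces \cite{LPS}; see \cite{BL,HKKS} for rougher data. For periodic fields it is not. Colin and M\'etivier \cite{CM} found a Hadamard instability of the non-zero constants, and concluded that the paraxial approximation is unsuitable in that setting. A related instability of the boundary value problem, and an existence theorem for analytic data, are given in \cite{Me}.

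The system \eqref{Z0} was obtained from the Euler--Maxwell equations by a formal expansion in \cite{T1}. After the study of a simplified system in \cite{CEGT}, Texier \cite{T2} justified the approximation when the carrier has wave number zero, the limit being then the classical Zakharov system. He asked whether his theorem extends to a propagating wave, which is the case of \eqref{Z0}. In the Sobolev framework the answer is negative: continuing \cite{LT}, Dumas, Lu and Texier \cite{DLT} showed that Raman resonances make the approximation unstable when the group velocity is not zero. To our knowledge, there has been no convergence theorem in this case. We prove one, and we show that its regularity assumptions cannot be weakened.

\bigbreak

The units are the inverse of the plasma frequency and the speed of light, and $\e^2$ is the ratio of the electron mass to the ion mass. The electrons have density $1+\nu$ and velocity $v$, and the ions have density $1+\mu$ and velocity $\e w$. The equations for $u=(B,E,\nu,v,\mu,w)$, a function of $t$ and $(x,z)\in\RR^2\times\RR$, are
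\begin{equation}\label{EM}
\left\{\begin{aligned}
&\D_tB+\nabla\times E=0,\qquad \D_tE-\nabla\times B=(1+\nu)v-\e(1+\mu)w,\\
&\D_t\nu+\nabla\cdot((1+\nu)v)=0,\qquad \D_t\mu+\e\nabla\cdot((1+\mu)w)=0,\\
&\D_tv+v\cdot\nabla v+\nabla h_e(\nu)=-E-v\times B,\\
&\D_tw+\e w\cdot\nabla w+\e\nabla h_i(\mu)=\e E+\e^2w\times B .
\end{aligned}\right.
\end{equation}
The enthalpies $h_e$, $h_i$ are real analytic near $0$ and vanish at $0$, with $h_e'(0)=\theta_e^2$, $h_i'(0)=\theta_i^2$, $0<\theta_e<1$ and $\theta_i>0$. This covers the isothermal and adiabatic laws. As in \cite{GIP}, we consider irrotational data:
\begin{equation}\label{con}
\nabla\cdot E=\mu-\nu,\qquad \nabla\times v=B,\qquad \nabla\times w=-\e B .
\end{equation}
These relations are propagated by \eqref{EM}. They hold in a plasma which was at rest and unmagnetized before the arrival of the pulse.

Fix a wave vector $\bk=(0,0,k)$ with $k>0$, and set
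\[
\omega_\perp(\kappa)=\sqrt{1+|\kappa|^2},\quad \omega_\ell(\kappa)=\sqrt{1+\theta_e^2|\kappa|^2},\quad
\omega=\omega_\perp(\bk),\quad \omega_\e=\sqrt{\omega^2+\e^2}.
\]
For $a\in\CC^3$, let $\pol(a)$ be the vector with components $B=i\bk\times a$, $E=i\omega a$, $v=a$, the others being zero. We write $P_\kappa$ for the orthogonal projection on $\kappa^\perp$, and identify $\bk^\perp$ with the plane of the variable $x$. The slow variables are $(T,X,Z)=(\e^2t,\e x,\e^2z)$. The limit system, for $a\in\CC^2$, $n\in\RR$ and $b\in\RR^2$, is
\begin{equation}\label{Z}
\left\{\begin{aligned}
&2i(\omega\D_T+k\D_Z)a+\Delta_Xa=na+\beta\,(a\cdot a)\,\bar a,\\
&\D_Tn+\nabla_X\cdot b=0,\qquad \D_Tb+\nabla_X(c_s^2n+|a|^2)=0,
\end{aligned}\right.
\end{equation}
with $c_s^2=\theta_e^2+\theta_i^2$ and $\beta=2k^2/(4\omega^2-1-4\theta_e^2k^2)$. The dot product is bilinear. The cubic term comes from the second harmonic. It vanishes for a circularly polarized beam, $a=A(1,i)/\sqrt2$, and then \eqref{Z} gives \eqref{Z0} after a change of units.

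A \emph{profile} is a function
\[
f(\phi,X,Z)=\int e^{i(j\phi+\xi\cdot X+\zeta Z)}\,d\hat f(\eta),\qquad \eta=(j,\xi,\zeta)\in\ZZ\times\RR^2\times\RR,
\]
where $\hat f$ is a finite measure. Its Fourier coefficients in $\phi$, or harmonics, are denoted by $f_j$. We use the norms
\begin{equation}\label{norm}
\|f\|_{\rho,m}=\int\Lambda^me^{\rho\Lambda}\,d|\hat f|,\qquad \Lambda(\eta)=1+|j|+|\xi|+|\zeta|^{1/2}.
\end{equation}
They allow localized beams, with compact support in $Z$ if desired, as well as periodic fields and sums of both. On profiles, $\nabla$ stands for $(\e\nabla_X,k\D_\phi+\e^2\D_Z)$.

Initial data $u^0=U^0(kz,\e x,\e^2z)$ are called \emph{$(\rho,M)$-admissible, with envelope $Y^0=(a^0,n^0,b^0)(X,Z)$}, if the profile $U^0$ is real, satisfies \eqref{con}, and
\begin{equation}\label{data}
\begin{gathered}
U^0=\e\big(\pol(a^0)e^{i\phi}+\cc\big)+\e^2R,\qquad \|Y^0\|_{\rho,2}+\|R\|_{\rho,2}\le M,\\
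\|R^\mu_0-n^0\|_{\rho,0}+\|P_\bk R^w_0-b^0\|_{\rho,0}\le M\e .
\end{gathered}
\end{equation}
Here $R^\mu$ and $R^w$ are components of $R$. The second line only identifies $n^0$ and $b^0$ with mean values of $R$; no corrector is imposed. For instance, if $a^0$, $n^0$, $\varphi$ have finite norms $\|\cdot\|_{\rho,4}$ and $b^0=\nabla_X\varphi$, one can take
\begin{gather*}
v=\e a^0e^{i\phi}+\cc,\qquad E=i\omega\e a^0e^{i\phi}+\cc,\qquad B=\nabla\times v,\\
w=\e\nabla\varphi-\e v,\qquad \mu=\e^2n^0,\qquad \nu=\mu-\nabla\cdot E.
\end{gather*}

We assume that no harmonic of the carrier is exactly resonant:
\begin{equation}\label{NR}
\big|\omega_\perp(j\bk)\pm\omega_\ell((j+1)\bk)\big|\ne\omega\qquad\text{for all }j\in\ZZ.
\end{equation}
This excludes only a discrete set of values of $k$. Indeed, the left side tends to infinity with $|j|$, locally uniformly in $k>0$, and each equality is an analytic condition on $k$ which fails at $k=0$.

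\begin{theo}\label{main}
Assume \eqref{NR}. For every $M$ there is $c>0$, and for every $\rho\in(0,1]$ there are $\e_0>0$ and $C$, with the following property. For $\e\le\e_0$ and all $(\rho,M)$-admissible data with envelope $Y^0$, the system \eqref{Z} has a solution $(a,n,b)$ with data $Y^0$ for $0\le T\le c\rho$, the system \eqref{EM} has a smooth solution $u$ with data $u^0$ for $0\le t\le c\rho\,\e^{-2}$, and on this interval
\begin{gather}
\sup_{x,z}\Big|u-\e\big(\pol(a)e^{i(kz-\omega_\e t)}+\cc\big)\Big|\le C\e^2,\label{est1}\\
\sup_{x,z}\Big|\frac k{2\pi}\int_z^{z+2\pi/k}\mu(t,x,z')\,dz'-\e^2n\Big|\le C\e^3,\label{est2}
\end{gather}
where $a$ and $n$ are evaluated at $(\e^2t,\e x,\e^2z)$.
\end{theo}

To show optimality, we consider the constant solution $(\ua,0,0)$ of \eqref{Z}, with $\ua$ a non-zero multiple of $(1,i)$. This is the solution studied in \cite{CM}. It is the envelope of an exact plane wave $\uu$ of \eqref{EM}, given in \eqref{plane} below, whose initial profile we call $\underline U^0$. For $s_1\ge1$ and $s_2\ge2$, let $\|\cdot\|^{s_1,s_2}_{\rho,m}$ be the weaker norm obtained by replacing $e^{\rho\Lambda}$ in \eqref{norm} with $\exp\rho(1+|j|+|\xi|^{1/s_1}+|\zeta|^{1/s_2})$.

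\begin{theo}\label{sharp}
Assume that $\omega>1+\omega_\ell(\bk)$. There are $c,C>0$ with the following property. Let $\rho\in(0,1]$, $s_1\ge1$, $s_2\ge2$ and $\alpha=\min(1/s_1,2/s_2)$. There are a sequence $\e\to0$, real profiles $U^0$ which are $2\pi$-periodic in all variables and satisfy \eqref{con}, and times $T_\e$, such that the solution $u$ of \eqref{EM} with data $U^0(kz,\e x,\e^2z)$ is smooth on $[0,T_\e\e^{-2}]$ and
\begin{gather}
\|U^0-\underline U^0\|^{s_1,s_2}_{\rho,2}=O(\e^N)\quad\text{for all }N,\\
T_\e\le C\rho\,\e^{1-\alpha},\\
\|(u-\uu)(T_\e\e^{-2})\|_{L^\infty}\ge c\,\e .
\end{gather}
\end{theo}

The assumption holds for large $k$, that is, for a sufficiently underdense plasma. The data in Theorem~\ref{sharp} satisfy \eqref{data} in the weaker norm, with envelope $(\ua,0,0)$, and the error becomes as large as the wave itself. If $s_1>1$ or $s_2>2$, this happens in a time $T_\e\to0$, so that neither index in Theorem~\ref{main} can be raised. If $(s_1,s_2)=(1,2)$, it happens before $T=C\rho$, although the solution of \eqref{Z} is global. Thus the time $c\rho$ cannot be improved either, except for the constant. We do not claim that these restrictions are necessary for beams which decay at infinity.

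Analyticity has been used against unstable resonances in the justification of the nonlinear Schr\"odinger approximation for model wave equations \cite{Ka,Sc,DHSZ}, and we owe this idea to those works. Here the system is quasilinear, the profiles are not analytic in $Z$, and a slow acoustic branch creates small divisors. We also use normal forms \cite{Sh}, cancellations in the spirit of the transparency relations of \cite{T1,T2}, and Grenier's scheme \cite{Gr} for passing from linear to nonlinear instability.

\section{The resonance mechanism}\label{s2}

For functions satisfying \eqref{con}, the identity $v\cdot\nabla v=\frac12\nabla|v|^2-v\times(\nabla\times v)$ and its analogue for $w$ turn \eqref{EM} into
\begin{equation}\label{ham}
\D_tu=L\big(u+N(u)\big),\qquad N(u)=Q(u,u)+H(u),
\end{equation}
where
\begin{multline*}
Lu=\big(-\nabla\times E,\ \ \nabla\times B+v-\e w,\ \ -\nabla\cdot v,\\
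-\theta_e^2\nabla\nu-E,\ \ -\e\nabla\cdot w,\ \ -\e\theta_i^2\nabla\mu+\e E\big).
\end{multline*}
We equip $\CC^{14}$ with the Hermitian product associated with
\[
|u|^2=|B|^2+|E|^2+\theta_e^2|\nu|^2+|v|^2+\theta_i^2|\mu|^2+|w|^2 .
\]
The symmetric bilinear map $Q$ is defined by
\begin{equation}\label{Q}
\begin{aligned}
2\langle Q(u_1,u_2),u_3\rangle={}&(v_1\cdot v_2)\bar\nu_3+(\nu_1v_2+\nu_2v_1)\cdot\bar v_3\\
&+(w_1\cdot w_2)\bar\mu_3+(\mu_1w_2+\mu_2w_1)\cdot\bar w_3 .
\end{aligned}
\end{equation}
The only non-zero components of $H(u)$ are $H^\nu=\theta_e^{-2}h_e(\nu)-\nu$ and $H^\mu=\theta_i^{-2}h_i(\mu)-\mu$. They vanish to second order at $0$.

The symbol $L(\kappa)$, obtained by replacing $\nabla$ with $i\kappa$, is skew-adjoint, and every vector in its range satisfies \eqref{con}. For $\kappa\ne0$, the constraints define a space of dimension $8$, spanned by the following eigenvectors.

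The \emph{transverse} modes, or light waves, have eigenvalues $\mp i\Omega_\perp$, where $\Omega_\perp^2=1+\e^2+|\kappa|^2$. They are
\begin{equation}\label{tr}
\pol^\pm_\kappa(V)=(i\kappa\times V,\ \pm i\Omega_\perp V,\ 0,\ V,\ 0,\ -\e V),\qquad V\cdot\kappa=0,
\end{equation}
and $|\pol^\pm_\kappa(V)|^2=2\Omega_\perp^2|V|^2$.

The \emph{longitudinal} modes have $B=0$ and $E,v,w$ parallel to $\kappa$. Their densities satisfy $\D_t^2\nu=-\omega_\ell^2\nu+\mu$ and $\D_t^2\mu=\e^2\nu-\e^2(1+\theta_i^2|\kappa|^2)\mu$. The eigenvalues are therefore $\mp i\Omega_\ell$ (Langmuir waves) and $\mp i\Omega_s$ (sound waves), where $\Omega_\ell>\Omega_s>0$ and
\[
\Omega_\ell^2+\Omega_s^2=\omega_\ell^2+\e^2(1+\theta_i^2|\kappa|^2),\qquad
\Omega_\ell^2\Omega_s^2=\e^2|\kappa|^2(c_s^2+\theta_e^2\theta_i^2|\kappa|^2).
\]
Hence, for small $\e$, uniformly in $\kappa$, and with $\langle\kappa\rangle=(1+|\kappa|^2)^{1/2}$,
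\begin{equation}\label{freq}
\Omega_\ell=\omega_\ell+O(\e^2\langle\kappa\rangle),\qquad \Omega_\ell\le\Omega_\perp,\qquad C^{-1}\e|\kappa|\le\Omega_s\le C\e|\kappa| .
\end{equation}

We index the branches by $\sigma\in\{\perp,\ell,s\}\times\{\pm\}$. We denote by $\Omega_\sigma$ the signed frequency and by $\Pi_\sigma(\kappa)$ the orthogonal projector, so that $L=-i\sum\Omega_\sigma\Pi_\sigma$. At $\kappa=0$ the eigenvalues are $\mp i\sqrt{1+\e^2}$ and $0$; we assign their eigenspaces to the branches $(\ell,\pm)$ and $(s,+)$. Then $u=\sum\Pi_\sigma u$ whenever $u$ satisfies \eqref{con}.

Since $\ua\cdot\ua=0$, the function
\begin{equation}\label{plane}
\uu=\e\big(\pol^+_\bk(\ua)e^{i\psi}+\cc\big),\qquad\psi=kz-\omega_\e t,
\end{equation}
is such that $LN(\uu)=0$. It is therefore an exact solution. It can decay into a light wave with wave vector $q$ and a Langmuir wave when
\begin{equation}\label{raman}
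\omega=\omega_\perp(q)+\omega_\ell(\bk-q).
\end{equation}
This is the Raman resonance \cite{Kr}. Under the assumption of Theorem~\ref{sharp}, the right side is less than $\omega$ at $q=0$ and tends to infinity with $|q|$. So every half line from the origin contains a solution $q\ne0$. Note that $q\neq\bk$.

We show in Section~\ref{s6} that the decay products are amplified by a factor
\[
e^{\gamma_0\e t}=e^{\gamma_0T/\e},\qquad\gamma_0>0 .
\]
In the slow variables, the wave vector $q$ corresponds to $|\xi|\sim\e^{-1}$ if it is orthogonal to $\bk$, and to $|\zeta|\sim\e^{-2}$ if it is parallel to $\bk$. In both cases $\Lambda\sim\e^{-1}$, and the amplification is of the form $e^{\gamma T\Lambda}$. This explains the weight in \eqref{norm} and the time $T\sim\rho$.

\begin{rem}
The instability of \cite{CM} has size $e^{\gamma T|\xi|^{1/2}}$ and lives at $|\zeta|\sim|\xi|^2$. It is thus of order $e^{\gamma T\Lambda^{1/2}}$, which our weight absorbs. The threshold for the validity of the model is set by a resonance that the model does not contain.
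\end{rem}

\begin{rem}\label{bri}
There is a second critical resonance, the Brillouin backscattering. It couples the carrier with a light wave near $-\bk$ and a sound wave near $2\bk$. These are harmonics of the carrier for every $k$, so they cannot be excluded by a condition like \eqref{NR}. Formally, the amplification is $e^{\gamma T/\sqrt\e}$. But the frequency of the sound wave, of order $\e$, shifts the resonance to $\Lambda\sim\e^{-1/2}$, and the amplification is again of the form $e^{\gamma T\Lambda}$. The rigorous counterpart of this remark is Lemma~\ref{l41}.
\end{rem}

\section{Scheme of the proof}

On profiles, $L$ is the Fourier multiplier $L(\kappa(\eta))$, with $\kappa(\eta)=(\e\xi,\,jk+\e^2\zeta)$. Let $\chi$ be the multiplier by the indicator function of $\{\Lambda\le\delta/\e\}$, where $\delta>0$ is small and depends only on $k,\theta_e,\theta_i$. We first solve the truncated equation
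\begin{equation}\label{trunc}
\D_tU=L\big(U+\chi N(U)\big),\qquad U(0)=\chi U^0 .
\end{equation}
This is an ordinary differential equation in the Banach space of the profiles with spectrum in $\{\Lambda\le\delta/\e\}$. Its solution is real and satisfies \eqref{con}. Let $\Pi$ be the projector on the transverse modes of the harmonics $j=\pm1$, and write
\begin{equation}\label{py}
U=\e p+\e^2y,\qquad \e p=\Pi U .
\end{equation}
Thus $p$ contains the forward and backward light waves at the wavelength of the laser, and $y$ contains all the rest.

In the next two propositions we assume \eqref{NR}, the data are $(\rho,M)$-admissible, and $\e$ is small in terms of $\rho$ and $M$. They are proved in Sections~\ref{s4} and~\ref{s5}.

\begin{prop}\label{p1}
There are $c>0$ and $K$, depending on $M$ but not on $\rho$, such that $U$ is defined for $0\le t\le c\rho\,\e^{-2}$ and satisfies
\[
\|p(t)\|_{\rho/2,2}+\|y(t)\|_{\rho/2,1}\le K .
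\]
\end{prop}

\begin{prop}\label{p2}
After decreasing $c$, independently of $\rho$, the system \eqref{Z} has a solution with data $Y^0$ on $[0,c\rho]$, and on this interval
\[
\big\|p-\big(\pol(a)e^{i(\phi-\omega_\e t)}+\cc\big)\big\|_{L^\infty}+\|y^\mu_0-n\|_{L^\infty}\le C(\rho,M)\,\e .
\]
\end{prop}

The truncation error is exponentially small, so a crude energy estimate is enough to remove it. We state this estimate in two settings. The first is $\RR^3$, with the norm
\[
\nn f^2=\sup_{\mathbf x_0\in\RR^3}\sum_{|I|\le3}\big\|e^{-\e\langle\mathbf x-\mathbf x_0\rangle}\D^If\big\|_{L^2}^2,
\]
which satisfies $\|f\|_{W^{1,\infty}}\le C\nn f\le C'\e^{-3/2}\|f\|_{W^{3,\infty}}$. The second is the torus $\TT^2$ with coordinates $(\phi,\vartheta)$, where $\nabla$ means $\bk\D_\phi+q\D_\vartheta$ for a fixed $q\in\RR^3$, and $\nn\cdot$ is the $H^3$ norm. Smooth functions are understood to have bounded derivatives. The proof is in Section~\ref{s7}.

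\begin{lem}\label{stab}
In both settings, for every $K_1$ there is $C_0$ such that the following holds for small $\e$. Let $u^a$ be a smooth solution of \eqref{EM} on $[0,t_1]$ up to a source term $f$, with $\|u^a(t)\|_{W^{4,\infty}}\le K_1\e$. Let $u^0$ be smooth, and suppose that on $[0,t_1]$
\[
\Theta(t):=C_0e^{C_0\e t}\nn{u^0-u^a(0)}+C_0\int_0^te^{C_0\e(t-t')}\nn{f(t')}\,dt'\le\e .
\]
Then \eqref{EM} has a smooth solution $u$ on $[0,t_1]$ with data $u^0$, and $\nn{u-u^a}\le\Theta$.
\end{lem}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $u^a=U(t,kz,\e x,\e^2z)$. Since $\kappa$ is bounded on the spectrum of $p$, Proposition~\ref{p1} gives
\[
\|u^a\|_{W^{4,\infty}}\le CK\e+C_\rho K\e^2\le K_1\e,
\]
with $K_1$ independent of $\rho$ once $\e$ is small. As $u^a$ satisfies \eqref{con}, it solves \eqref{EM} up to the source $f$ whose profile is $-L(1-\chi)N(U)$. The norms $\|N(U)\|_{\rho/2,0}$ and $\|U^0\|_{\rho/2,0}$ are bounded, and $\langle\kappa\rangle\le C\Lambda^2$. Therefore
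\[
\|f\|_{W^{3,\infty}}+\|u^0-u^a(0)\|_{W^{3,\infty}}\le C\sup_{\Lambda>\delta/\e}\Lambda^8e^{-\rho\Lambda/2}\le C_\rho e^{-\rho\delta/(3\e)} .
\]
Decrease $c$ so that $C_0c\le\delta/6$. For $t\le c\rho\e^{-2}$ we get $\Theta\le C_\rho\e^{-7/2}e^{-\rho\delta/(6\e)}\le\e^3$. By Lemma~\ref{stab}, $u$ exists on this interval and $\|u-u^a\|_{L^\infty}\le C\e^3$. Now \eqref{est1} follows from \eqref{py} and Proposition~\ref{p2}. So does \eqref{est2}, because $U^\mu=\e^2y^\mu$ and the mean of $y^\mu(t,kz',\e x,\e^2z')$ over one wavelength is $y^\mu_0+O(\e^2)$.
\end{proof}

We turn to the instability. Fix $q\ne0$ satisfying \eqref{raman}, and look for solutions $u=\uu+r(t,\psi,\vartheta)$ on $\TT^2$, where $\psi=\phi-\omega_\e t$. As the densities of $\uu$ vanish, \eqref{ham} becomes
\begin{equation}\label{pert}
\D_tr=\omega_\e\D_\psi r+L\big(r+2Q(\uu,r)\big)+LN(r).
\end{equation}
The linear part acts on $f(\psi)e^{il\vartheta}$, $l\in\ZZ$, through an operator $\cL_l$. Let $\cH^m$ be the algebra of the periodic functions $f(\psi)$ with finite norm $\sum(1+|j|)^me^{2|j|}|f_j|$. The next result is proved in Section~\ref{s6}.

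\begin{prop}\label{p3}
There is $\gamma_0>0$ with the following property. Given an integer $D\ge2$ and a sequence $\e\to0$, there are a subsequence, an integer $l$, bounded numbers $\lambda_\e\in\CC$, and functions $f_\e$ bounded in $\cH^1$, such that
\[
\cL_lf_\e=\lambda_\e f_\e,\qquad\|f_\e\|_{L^2}=1,\qquad\e^{-1}\re\lambda_\e\to\gamma\ge\gamma_0,
\]
and, for all integers $d,d'\ge0$ with $2\le d+d'\le D$,
\begin{equation}\label{res}
\big\|\big(d\lambda_\e+d'\bar\lambda_\e-\cL_{(d-d')l}\big)^{-1}\big\|_{\cH^0\to\cH^1}\le C/\e .
\end{equation}
\end{prop}

We shall use twice the following observation. If $(\lambda-\cL_l)f=Lg$ and $\re\lambda\ne0$, then $(\lambda-ij\omega_\e)f_j$ lies in the range of $L(j\bk+lq)$ for every $j$. Hence $fe^{il\vartheta}$ satisfies \eqref{con}.

\begin{proof}[Proof of Theorem~\ref{sharp}]
If $\alpha=1/s_1$, take $q$ along the $x_1$ axis and start from the sequence $\e=|q|/N$, $N\in\mathbb N$. Otherwise take $q$ along the $z$ axis and $\e^2=|q|/N$. Choose $K_1$ with $\|\uu\|_{W^{4,\infty}}\le(K_1-1)\e$, let $C_0$ be given by Lemma~\ref{stab} on $\TT^2$, and apply Proposition~\ref{p3} with $D\gamma_0>C_0$.

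For $\Gamma_0\in\CC$, set $\Gamma(t)=\Gamma_0e^{\lambda_\e t}$ and
\[
r^a=\e\sum_{1\le d+d'\le D}\Gamma^d\bar\Gamma^{d'}e^{i(d-d')l\vartheta}f_{dd'}(\psi),\qquad f_{10}=f_\e,\quad f_{01}=\bar f_\e .
\]
In the Taylor expansion of $N(r^a)$, the coefficient of $\Gamma^d\bar\Gamma^{d'}$ is $\e^2e^{i(d-d')l\vartheta}g_{dd'}$, where $g_{dd'}$ is a polynomial in $\e$ and in the coefficients of lower total degree. For $d+d'\geq2$ we define inductively
\[
f_{dd'}=\e\big(d\lambda_\e+d'\bar\lambda_\e-\cL_{(d-d')l}\big)^{-1}Lg_{dd'} .
\]
By \eqref{res}, these functions are bounded in $\cH^1$, and $f_{d'd}=\bar f_{dd'}$. Thus $r^a$ is real and satisfies \eqref{con}. While $|\Gamma|\le1$, it solves \eqref{pert} up to an error $O(\e^2|\Gamma|^{D+1})$ in $H^3(\TT^2)$.

Let $\Gamma_1>0$ be a small constant, and let $t_1$ be the time at which $|\Gamma|=\Gamma_1$. On $[0,t_1]$ we have $\|r^a\|_{W^{4,\infty}}\le\e$. We apply Lemma~\ref{stab} with $u^a=\uu+r^a$ and $u^0=u^a(0)$. Since $(D+1)\re\lambda_\e\ge(C_0+\gamma_0/2)\e$, we have $\Theta\le C\e|\Gamma|^{D+1}\le\e$. Hence $u$ exists on $[0,t_1]$ and
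\[
\|(u-\uu)(t_1)\|_{L^2}\ge\e\big\|2\re\big(\Gamma(t_1)e^{il\vartheta}f_\e\big)\big\|_{L^2}-C\e\Gamma_1^2 .
\]
We use normalized measures on the tori. The mean of the squared norm on the right over the argument of $\Gamma_0$ is $2\Gamma_1^2$. So, for a suitable argument and $\Gamma_1$ small, the right side is at least $\e\Gamma_1/2$.

We return to $\RR^3$ by setting $\phi=kz$ and $\vartheta=\vartheta_0+q\cdot(x,z)$. The constant $\vartheta_0$ is chosen so that a point of $\TT^2$ where $|u-\uu|(t_1)$ is maximal is attained. In the slow variables, $\vartheta-\vartheta_0$ is $\pm NX_1$ or $\pm NZ$. The initial profile is therefore periodic, and
\[
\|U^0-\underline U^0\|^{s_1,s_2}_{\rho,2}\le C\e^{-1}|\Gamma_0|\exp(C_1\rho\,\e^{-\alpha})
\]
for some $C_1\ge1$ independent of $\rho$. Take $|\Gamma_0|=\exp(-2C_1\rho\,\e^{-\alpha})$. Then this norm is smaller than any power of $\e$, and $T_\e=\e^2t_1\le4C_1\gamma_0^{-1}\rho\,\e^{1-\alpha}$.
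\end{proof}

\section{The truncated equation}\label{s4}

This section contains the proof of Proposition~\ref{p1}. The constants implied by $\ls$ are independent of $\e$, of the frequencies, and of the radius $r\in[0,1]$ in the norms.

We use two elementary facts. First, let $\cB$ be a multilinear operator with Borel symbol $\mathsf b(\eta_1,\dots,\eta_d)$. This means that the Fourier transform of $\cB(f^1,\dots,f^d)$ is the image of $\mathsf b\,\hat f^1\otimes\dots\otimes\hat f^d$ under the addition of frequencies. Since $\Lambda$ is subadditive, we have, with $\Lambda_i=\Lambda(\eta_i)$,
\begin{equation}\label{mult}
\|\cB(f^1,\dots,f^d)\|_{r,m}\le\int|\mathsf b|\,(\Lambda_1+\dots+\Lambda_d)^m\prod_ie^{r\Lambda_i}\,d|\hat f^i|(\eta_i).
\end{equation}
Second, if $\D_tf=\cA f+g$, where $\cA$ is a skew-adjoint multiplier, and $r(t)=r_0-\lambda t$, then
\begin{equation}\label{CK}
\|f(t)\|_{r(t),m}+\lambda\int_0^t\|f\|_{r(t'),m+1}\,dt'\le\|f(0)\|_{r_0,m}+\int_0^t\|g\|_{r(t'),m}\,dt' .
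\end{equation}
This follows from $|\hat f(t)|\le|\hat f(0)|+\int_0^t|\hat g|\,dt'$ and the identity $e^{r(t)\Lambda}+\lambda\Lambda\int_{t'}^te^{r(t'')\Lambda}dt''=e^{r(t')\Lambda}$.

All the frequencies below lie in the support of $\chi$. There, for $\e\le\delta\le\min(1,k/2)$, \eqref{freq} gives
\begin{equation}\label{near}
\begin{gathered}
|\kappa-j\bk|\le\e\Lambda\le\delta,\qquad |L(\kappa)|\ls1+|j|,\\
|\Omega_\perp(\kappa)-\omega_\perp(j\bk)|+|\Omega_\ell(\kappa)-\omega_\ell(j\bk)|+\Omega_s(\kappa)\ls\delta .
\end{gathered}
\end{equation}

The vectors $Q(p,p)$ and $H(U)$ have only density components, so $\Pi$ annihilates them. Also $H(U)=H(\e^2y)$. Hence \eqref{trunc} reads
\begin{equation}\label{sys}
\left\{\begin{aligned}
&\D_tp=Lp+\e^2F,\\
&\D_ty=Ly+L\chi Q(p,p)+\e\cT(p,y)+\e^2G,
\end{aligned}\right.
\end{equation}
where $\cT(p,y)=2L(1-\Pi)\chi Q(p,y)$ and
\[
F=L\Pi\chi\big(2Q(p,y)+\e Q(y,y)\big),\qquad G=L(1-\Pi)\chi\big(Q(y,y)+\e^{-4}H(\e^2y)\big).
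\]
By \eqref{CK}, terms of size $\e^2$ which lose one power of $\Lambda$ are harmless. We have to remove the larger ones.

Decompose a multilinear operator into components with inputs on branches $\sigma_i$ and output on a branch $\sigma$. With $\kappa_i=\kappa(\eta_i)$ and $\kappa=\sum\kappa_i$, the phase of such a component is
\[
\Phi=\Omega_\sigma(\kappa)-\sum_i\Omega_{\sigma_i}(\kappa_i).
\]
We say that an operator $\cR$ is \emph{removable} if the symbol of each of its components is $O(|\Phi|)$. Dividing these symbols by $i\Phi$, we then obtain an operator $\cB$ with bounded symbol such that
\begin{equation}\label{hom}
\sum_i\cB(f^1,\dots,Lf^i,\dots,f^d)-L\cB(f^1,\dots,f^d)=\cR(f^1,\dots,f^d).
\end{equation}
In the three lemmas below, the arguments denoted by $p$ are restricted to the range of $\Pi$, and those denoted by $y$ to its kernel. The constant $\delta$ is chosen small enough.

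\begin{lem}\label{l41}
There holds $L\chi Q(p,p)=\cR(p,p)+\e^2\cS(p,p)$, where $\cR$ is removable and the symbol of $\cS$ is $O(\max(\Lambda_1,\Lambda_2)^2)$.
\end{lem}

\begin{proof}
The output is longitudinal, its harmonic is $j=0$ or $\pm2$, and the symbol is $O(|\Omega_\sigma(\kappa)|)$. By \eqref{near}, the sum of the input frequencies is within $O(\delta)$ of $0$ or $\pm2\omega$.

{\bf a)} If the output is a Langmuir wave, then $|\Phi|\gtrsim1$, because $1\le\omega_\ell(j\bk)<2\omega$. This part goes into $\cR$.

{\bf b)} If it is a sound wave with $j=0$, then $\Omega_s\ls\e|\kappa|\le\e^2\Lambda$. This part goes into $\e^2\cS$.

{\bf c)} If it is a sound wave with $j=\pm2$, then $\Omega_s$ is comparable to $\e$. The region $\max(\Lambda_1,\Lambda_2)\ge c_0\e^{-1/2}$ goes into $\e^2\cS$. Elsewhere we use $|\kappa_i|^2=k^2+O(\e^2\Lambda_i^2)$, which gives $\Omega_\perp(\kappa_i)=\omega_\e+O(c_0^2\e)$. If the input frequencies have opposite signs and $c_0$ is small, then $|\Phi|\ge\Omega_s/2$. If they have the same sign, then $|\Phi|\gtrsim1$. This part goes into $\cR$.
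\end{proof}

Let $\cB_1$ be the solution of \eqref{hom} for this operator $\cR$.

\begin{lem}\label{l42}
There holds $\cT=\cT_0+\e\cT_1$, where $\cT_0$ has a bounded symbol and is removable, and the symbol of $\cT_1$ is $O(\Lambda_1\Lambda_2)$.
\end{lem}

\begin{proof}
Let $u_1,u_2$ be unit eigenvectors for the inputs and $u_3$ one for the output. Their harmonics are $j_1=\pm1$, $j_2$ and $j=j_1+j_2$. Since $u_1$ is transverse, $\nu_1=\mu_1=0$ and $w_1=-\e v_1$. By \eqref{Q}, the corresponding coefficient of $\cT$ has modulus
\begin{equation}\label{coef}
|\Omega_\sigma(\kappa)|\,\big|(v_1\cdot v_2)\bar\nu_3+\nu_2\,v_1\cdot\bar v_3-\e(v_1\cdot w_2)\bar\mu_3-\e\mu_2\,v_1\cdot\bar w_3\big| .
\end{equation}
It vanishes if $u_2$ and $u_3$ are both transverse. Three cases remain. We put the first two in $\cT_0$ and the third in $\e\cT_1$.

{\bf a)} \emph{Exactly one of $u_2,u_3$ is transverse.} By \eqref{tr}, its densities vanish and its velocities are $O(\langle\kappa\rangle^{-1})$, since $\langle\kappa_2\rangle$ and $\langle\kappa\rangle$ are comparable. Thus \eqref{coef} is bounded. The harmonic $j'$ of the transverse wave is not $\pm1$, and that of the other wave is $j'\pm1$. Up to $O(\delta)$, the phase is
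\[
\pm\omega\pm\omega_\perp(j'\bk)\qquad\text{or}\qquad\pm\omega\pm\omega_\perp(j'\bk)\pm\omega_\ell((j'\pm1)\bk),
\]
for a sound wave and a Langmuir wave respectively. The first expression is not zero because $j'\ne\pm1$. The second is not zero by \eqref{NR}, applied to $j'$ or $-j'$. Both tend to infinity in modulus with $|j'|$, as $\theta_e<1$. Hence $|\Phi|\gtrsim1$.

{\bf b)} \emph{Both are longitudinal and $jj_2=0$.} Then $\kappa$ is bounded, and so is \eqref{coef}. Up to $O(\delta)$, the phase is $\pm\omega\pm\omega'\pm\omega''$, with $\omega'\in\{0,1\}$ and $\omega''\in\{0,\omega_\ell(\bk)\}$. This is not zero, by \eqref{NR} for $j=0$ and because $\omega>\omega_\ell(\bk)>1$. Again $|\Phi|\gtrsim1$.

{\bf c)} \emph{Both are longitudinal and $jj_2\ne0$.} Then $v_2,w_2$ are parallel to $\kappa_2$, and $v_3,w_3$ are parallel to $\kappa$. Moreover $|\kappa_2|$ and $|\kappa|$ are comparable, and $|\Omega_\sigma(\kappa)|\ls|\kappa|$. Since $v_1\cdot\kappa_1=0$, we have $v_1\cdot\kappa=v_1\cdot\kappa_2$, and \eqref{coef} is $O(|v_1\cdot\kappa_2|)$. Finally, by \eqref{near},
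\[
|v_1\cdot\kappa_2|=|v_1\cdot(\kappa_2-j_1j_2\kappa_1)|\le\e\Lambda_2+|j_2|\,\e\Lambda_1\le2\e\Lambda_1\Lambda_2 .\qedhere
\]
\end{proof}

\begin{lem}\label{l43}
The trilinear operator $\cT_0(p,\cB_1(p,p))$ is removable.
\end{lem}

\begin{proof}
Its symbol is bounded, and the sum of the three input frequencies is within $O(\delta)$ of $\pm\omega$ or $\pm3\omega$. The wave $\cB_1(p,p)$ is longitudinal, with harmonic $0$ or $\pm2$. In case a) of the preceding proof, the output is transverse with $j=\pm3$, and $\omega<\omega_\perp(3\bk)<3\omega$. In case b), it is longitudinal with $j=\pm1$, and $\omega_\ell(\bk)<\omega$. In both cases $|\Phi|\gtrsim1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p1}]
Let $\cB_2$ and $\cB_3$ solve \eqref{hom} for $\cT_0$ and for the operator of Lemma~\ref{l43}. Set
\begin{equation}\label{change}
y'=y-\cB_1(p,p),\qquad y''=y'-\e\cB_2(p,y')-\e\cB_3(p,p,p).
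\end{equation}
By \eqref{sys} and \eqref{hom},
\[
\D_ty'=Ly'+\e\cT(p,y)+\e^2G',\qquad\D_ty''=Ly''+\e^2G'',
\]
where
\begin{align*}
G'={}&G+\cS(p,p)-\cB_1(F,p)-\cB_1(p,F),\\
G''={}&G'+\cT_1(p,y)-\cB_2\big(p,\cT(p,y)+\e G'\big)-\e\cB_2(F,y')\\
&-\e\big(\cB_3(F,p,p)+\cB_3(p,F,p)+\cB_3(p,p,F)\big).
\end{align*}

Let $r=r(t)=\rho-\lambda\e^2t$, with $\lambda$ to be chosen, and write $\|\cdot\|_m$ for $\|\cdot\|_{r(t),m}$. Put
\[
\cE=\|p\|_2+\|y\|_1,\qquad\cD=\|p\|_3+\|y\|_2,
\]
and define $\cE''$, $\cD''$ in the same way with $y''$ in place of $y$. Note that $p$ carries one more power of $\Lambda$ than $y$; this is what absorbs $\cS$.

For $j=1$ and $a\in\bk^\perp$, \eqref{near} gives
\begin{equation}\label{init}
|\pol(a)-\pol^+_\kappa(P_\kappa a)|\ls\e\Lambda|a| .
\end{equation}
With \eqref{data}, this shows that $\cE(0)$ and $\cE''(0)$ are bounded by a constant $M_1$ which depends only on $M$.

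Consider a time interval on which $r\ge\rho/2$ and $\cE\le K$, and let $\e$ be small in terms of $K$. The multiplier $L\Pi$ is bounded, and $|L|\ls\Lambda$. By \eqref{mult}, applied term by term to the Taylor series in the case of $H$,
\begin{gather*}
\|F\|_2\ls(\|p\|_0+\|y\|_0)\|y\|_2+\|p\|_2\|y\|_0,\qquad\|G\|_1\ls\|y\|_0\|y\|_2,\\
\|\cS(p,p)\|_1\ls\|p\|_0\|p\|_3,\\
\|\cT(p,y)\|_1+\|\cT_1(p,y)\|_1\ls\|p\|_2\|y\|_1+\|p\|_1\|y\|_2 .
\end{gather*}
All the right sides are $O(K\cD)$. The symbols of the $\cB_i$ are bounded, so $\|F\|_2+\|G''\|_1\le C(K)\cD$. For the same reason, \eqref{change} gives
\[
\|y\|_1\le\|y''\|_1+C_*\|p\|_1^2+\e C(K),\qquad\|y\|_2\le\|y''\|_2+C(K)\|p\|_2+\e C(K)\|y\|_2,
\]
with $C_*$ independent of $K$. The second inequality yields $\cD\le C(K)\cD''$. We can therefore choose $\lambda=\lambda(K)$ such that
\[
\|F\|_2+\|G''\|_1\le\lambda\cD'' .
\]
Now \eqref{CK}, applied to $p$ and to $y''$, shows that $\cE''(t)\le\cE''(0)\le M_1$. Consequently
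\[
\cE\le M_1+C_*M_1^2+\e C(K).
\]
With $K=M_1+C_*M_1^2+2$ and $\e$ small, this is at most $K-1$. By continuity, the solution exists and satisfies $\cE\le K$ as long as $r\ge\rho/2$. This proves the proposition with $c=1/(2\lambda)$.
\end{proof}

\section{The limit equation}\label{s5}

Since $p$ also contains a backward wave, we consider the following larger system, for $Y=(a_+,a_-,n,b)$ with $a_\pm\in\CC^3$ and a real constant $\beta'$ given below:
\begin{equation}\label{Z2}
\left\{\begin{aligned}
&(\pm2i\omega\D_T+2ik\D_Z+\Delta_X)a_\pm=na_\pm+\beta(a_\pm\cdot a_\pm)\bar a_\pm+\beta'(a_+\cdot a_-)\bar a_\mp,\\
&\D_Tn+\nabla_X\cdot b=0,\qquad\D_Tb+\nabla_X\big(c_s^2n+|a_+|^2+|a_-|^2\big)=0 .
\end{aligned}\right.
\end{equation}
When $a_-=0$ and $a_+\in\bk^\perp$, this is \eqref{Z}. We write it as $\D_TY=\cA Y+\cF(Y)$. The linear part $\cA$ is skew-adjoint for the norm $|a_+|^2+|a_-|^2+c_s^2|n|^2+|b|^2$, and $\cF$ is a polynomial involving at most one derivative in $X$.

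\begin{lem}\label{l51}
Given $K$, there is $c>0$ such that the following holds on $[0,c\rho]$, for all $\rho\in(0,1]$.

{\rm i)} If $Y$ and $Y'$ are bounded by $K$ in the norm $\|\cdot\|_{\rho/3,1}$ and solve \eqref{Z2} up to sources $f$ and $f'$, then
\[
\|(Y-Y')(T)\|_{\rho/6,0}\le\|(Y-Y')(0)\|_{\rho/3,0}+\int_0^T\|f-f'\|_{\rho/3,0}\,dT' .
\]

{\rm ii)} If $\|Y(0)\|_{\rho,1}\le K$, then \eqref{Z2} has a solution with $\|Y(T)\|_{\rho/2,1}\le K$. It satisfies $a_-=0$ and $a_+\in\bk^\perp$ if the data do.
\end{lem}

\begin{proof}
For arguments bounded by $K$ in the norm $\|\cdot\|_{r,1}$, \eqref{mult} gives
\[
\|\cF(Y)-\cF(Y')\|_{r,0}\le C(K)\|Y-Y'\|_{r,1},\qquad\|\cF(Y)\|_{r,1}\le C(K)\|Y\|_{r,2}.
\]
The first bound and \eqref{CK}, with $r=\rho/3-C(K)T$, prove i).

For ii), truncate the data and $\cF$ to $\{\Lambda\le N\}$. By the second bound and \eqref{CK}, with $r=\rho-C(K+1)T$, the solutions $Y_N$ of the truncated systems exist and satisfy $\|Y_N\|_{\rho/2,1}\le K$ on $[0,c\rho]$. They solve \eqref{Z2} up to sources which tend to zero in the norm $\|\cdot\|_{\rho/3,0}$. By i) they form a Cauchy sequence for $\|\cdot\|_{\rho/6,0}$, hence by interpolation for each of the norms $\|\cdot\|_{\rho/3,m}$. The limit is the required solution. The last assertion holds for each $Y_N$.
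\end{proof}

\begin{proof}[Proof of Proposition~\ref{p2}]
In this proof, $f=O(\e^d)$ means that $\|f\|_{\rho/3,m}\le C_m\e^d$ for every $m$, uniformly for $T\in[0,c\rho]$. The constants $C_m$ may depend on $\rho$ and $M$. By Proposition~\ref{p1}, $p$ and $y$ are $O(1)$. The class $O(1)$ is stable under products and spatial derivatives. If $f=O(1)$, then $(1-\chi)f=O(\e^d)$ for all $d$, so we can omit $\chi$ in the formulas below.

For $f,g=O(1)$, we write $f\approx g$ if $\int_0^T(f-g)\,dT'=O(\e)$. This relation is preserved by spatial derivatives. Integrating by parts, we see that it is also preserved by multiplication by a \emph{slow} function, meaning a function $h$ such that $h$ and $\D_Th$ are $O(1)$. Let $\varpi=e^{i\omega_\e t}$. Another integration by parts gives
\begin{equation}\label{ibp}
\varpi^d\D_tf\approx-id\omega\,\varpi^df\qquad\text{if }f,\ \D_tf=O(1).
\end{equation}
In particular, $\varpi^df\approx0$ if $d\ne0$, $f=O(1)$ and $\D_tf=O(\e)$.

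We write $\nu,v,\dots$ for the components of $U$, and set $V=p^v$ and $(\tilde\nu,\tilde\mu,\tilde w)=\e^{-2}(\nu,\mu,w)$. These are all $O(1)$, since $p^w=-\e V$.

\medbreak
{\bf a)} \emph{The light waves.} Define $a_\pm$ by
\[
p_1=\varpi^{-1}\pol^+_\kappa(a_+)+\varpi\,\pol^-_\kappa(a_-),\qquad\text{so that}\quad V_1=\overline{V_{-1}}=\varpi^{-1}a_++\varpi a_- .
\]
By \eqref{tr}, the $v$ component of $\Pi_{(\perp,\pm)}N(U)$ is $(2\Omega_\perp^2)^{-1}P_\kappa(\nu v-\e\mu w)$. Projecting \eqref{trunc}, we find, up to a negligible error,
\[
\pm i\D_Ta_\pm=\frac{\Omega_\perp-\omega_\e}{\e^2}\,a_\pm+\frac{\varpi^{\pm1}}{2\Omega_\perp}P_\kappa\,\e^{-3}(\nu v-\e\mu w)_1 .
\]
For $j=1$ we have $\e^{-2}(\Omega_\perp-\omega_\e)=(|\xi|^2+2k\zeta)/(2\omega)+O(\e^2\Lambda^4)$ and $P_\kappa=P_\bk+O(\e\Lambda)$. Also $P_\bk V=V+O(\e)$. Hence
\begin{equation}\label{apm}
\begin{aligned}
(\pm2i\omega\D_T&+2ik\D_Z+\Delta_X)a_\pm=\varpi^{\pm1}(\tilde\nu V)_1+O(\e)\\
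&=\tilde\nu_0a_\pm+\varpi^{\pm2}\tilde\nu_0a_\mp+\varpi^{\pm2}\tilde\nu_2\bar a_\pm+\tilde\nu_2\bar a_\mp+O(\e).
\end{aligned}
\end{equation}
In particular, $a_+$ and $a_-$ are slow.

\medbreak
{\bf b)} \emph{The densities.} Since $\nabla\cdot V=0$, the two continuity equations give $\D_t\tilde\nu=O(1)$ and $\D_t\tilde\mu=O(\e)$. Thus $\D_t(\nu v)=O(\e^3)$. We take the divergence of the equations for $v$ and $w$ in \eqref{trunc} and use $\nabla\cdot E=\mu-\nu$. This yields
\begin{gather*}
\D_t^2\tilde\nu+(1-\theta_e^2\Delta)\tilde\nu-\tilde\mu=\tfrac12\Delta(V\cdot V)+O(\e),\\
\e\,\D_T\nabla\cdot\tilde w=(1-\theta_i^2\Delta)\tilde\mu-\tilde\nu+O(\e).
\end{gather*}
On the harmonic $j\in\{0,2\}$, $\Delta$ can be replaced by $-j^2k^2$, with an error $O(\e^2)$. Using \eqref{ibp} twice, we obtain
\begin{gather*}
(1+\theta_e^2j^2k^2-d^2\omega^2)\,\varpi^d\tilde\nu_j-\varpi^d\tilde\mu_j\approx-\tfrac12j^2k^2\,\varpi^d(V\cdot V)_j,\\
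(1+\theta_i^2j^2k^2)\tilde\mu_j\approx\tilde\nu_j,\qquad\varpi^d\tilde\mu_j\approx0\quad\text{for }d\ne0 .
\end{gather*}
Now $(V\cdot V)_2=\varpi^{-2}a_+\cdot a_++2a_+\cdot a_-+\varpi^2a_-\cdot a_-$. Taking $d=0$ and $d=\pm2$, we conclude that
\begin{equation}\label{dens}
\tilde\nu_0\approx\tilde\mu_0,\qquad\varpi^{\pm2}\tilde\nu_0\approx0,\qquad\varpi^{\pm2}\tilde\nu_2\approx\beta\,a_\pm\cdot a_\pm,\qquad\tilde\nu_2\approx\beta'a_+\cdot a_-,
\end{equation}
with $\beta'=-4k^2/\big(1+4\theta_e^2k^2-(1+4\theta_i^2k^2)^{-1}\big)$.

\medbreak
{\bf c)} \emph{The mean flow.} Set $n^\e=\tilde\mu_0$ and $b^\e=\e^{-2}P_\bk(w+\e v)_0$, so that $b^\e=P_\bk\tilde w_0+O(\e)$. On the harmonic $0$, $\e^{-1}\nabla=(\nabla_X,\e\D_Z)$. The electric field cancels in the equation for $w+\e v$. Therefore
\begin{gather*}
\D_Tn^\e+\nabla_X\cdot b^\e=O(\e),\\
\D_Tb^\e+\nabla_X\big(\theta_i^2\tilde\mu_0+\theta_e^2\tilde\nu_0+\tfrac12(V\cdot V)_0\big)=O(\e).
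\end{gather*}
Moreover $\frac12(V\cdot V)_0=V_1\cdot\overline{V_1}\approx|a_+|^2+|a_-|^2$.

\medbreak
{\bf d)} \emph{Conclusion.} Let $Y^\e=(a_+,a_-,n^\e,b^\e)$. By \eqref{apm}, \eqref{dens} and c),
\[
J(T):=\int_0^T\big(\D_TY^\e-\cA Y^\e-\cF(Y^\e)\big)\,dT'=O(\e).
\]
Hence $Y^\e-J$ solves \eqref{Z2} up to a source $O(\e)$. By Proposition~\ref{p1}, it is bounded in the norm $\|\cdot\|_{\rho/3,1}$ by a constant independent of $\rho$, once $\e$ is small. By \eqref{data} and \eqref{init}, its initial value differs from $(a^0,0,n^0,b^0)$ by at most $C\e$ in the norm $\|\cdot\|_{\rho/3,0}$.

Let $(a,0,n,b)$ be the solution with these data given by Lemma~\ref{l51}~ii). Part i) of the lemma shows that
\[
\|a_+-a\|_{\rho/6,0}+\|a_-\|_{\rho/6,0}+\|n^\e-n\|_{\rho/6,0}\le C\e
\]
on $[0,c\rho]$, for a smaller $c$ which is still independent of $\rho$. Since $\pol^+_\kappa(a_+)=\pol(a_+)+O(\e)$, the proposition follows.
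\end{proof}

\section{The linear instability}\label{s6}

We write $\cL_l=\cL_l^0+\e\cM_l$, where $\cM_lf=2LQ(\e^{-1}\uu,f)$ and $\cL^0_l$ acts on the harmonic $j$ by the skew-adjoint matrix $ij\omega_\e+L(j\bk+lq)$. For fixed $l$, the operator $\cM_l$ is bounded from $\cH^1$ to $\cH^0$, uniformly in $\e$, and it couples the harmonic $j$ only to $j\pm1$. The eigenvalues of $\cL^0_l$ are the numbers
\[
i\big(j\omega_\e-\Omega\big),\qquad\Omega\in\{0,\pm\Omega_\perp,\pm\Omega_\ell,\pm\Omega_s\}(j\bk+lq).
\]
Since $|\Omega|\le|j|k+C_l$ and $\omega>k$, their modulus grows linearly with $|j|$. This allows a reduction to finite dimension.

\begin{lem}\label{l61}
Fix $l$, a sequence $\e\to0$, and a bounded sequence of real numbers $\tau_\e$. Along a subsequence, there is a finite matrix $\cK$ with the following properties.

{\rm i)} If $\varsigma_\e\to\varsigma$ and $\varsigma$ is not an eigenvalue of $\cK$, then for small $\e$
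\[
\|(i\tau_\e+\e\varsigma_\e-\cL_l)^{-1}\|_{\cH^0\to\cH^1}\le C/\e .
\]

{\rm ii)} If $\varsigma$ is an eigenvalue of $\cK$, then $\cL_l$ has an eigenvalue $i\tau_\e+\e(\varsigma+o(1))$, with an eigenfunction which has norm one in $L^2$ and is bounded in $\cH^1$.
\end{lem}

\begin{proof}
We omit the index $l$. There is $j_0$ such that, for $|j|>j_0$, the eigenvalues of $\cL^0$ on the harmonic $j$ are at distance at least $c|j|$ from $i\tau_\e$. On the other harmonics, choose orthonormal bases of eigenvectors. After extraction, these vectors converge, and for each of the corresponding eigenvalues $\lambda^0_\e$, the ratio $(\lambda_\e^0-i\tau_\e)/\e$ has a finite or infinite limit. Let $\sP$ be the orthogonal projector on the eigenvectors for which the limit is finite, and let $\sP'=1-\sP$. In the chosen basis, define
\begin{equation}\label{K}
\cK=\lim\big(\e^{-1}(\cL^0-i\tau_\e)\sP+\sP\cM\sP\big).
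\end{equation}

Let $\lambda=i\tau_\e+\e\varsigma$, with $\varsigma$ in a fixed disc. By construction, the norm of $\e(\lambda-\cL^0)^{-1}\sP'$ from $\cH^0$ to $\cH^1$ tends to zero, uniformly in $\varsigma$. By a Neumann series, $\sP'(\lambda-\cL)\sP'$ has an inverse $\mathsf R$ on the range of $\sP'$. This inverse is holomorphic in $\varsigma$, and $\e\|\mathsf R\|_{\cH^0\to\cH^1}\to0$. The equation $(\lambda-\cL)f=g$ is equivalent to
\[
\sP'f=\mathsf R\sP'(g+\e\cM\sP f),\qquad\e\,\mathsf S_\e(\varsigma)\sP f=\sP g+\e\sP\cM\mathsf R\sP'g,
\]
where
\[
\mathsf S_\e(\varsigma)=\varsigma-\e^{-1}(\cL^0-i\tau_\e)\sP-\sP\cM\sP-\e\sP\cM\mathsf R\sP'\cM\sP .
\]
The matrix $\mathsf S_\e(\varsigma)$ converges uniformly to $\varsigma-\cK$. This proves i). In case ii), Hurwitz's theorem provides zeros of $\det\mathsf S_\e$ which tend to the given eigenvalue. The corresponding eigenfunctions satisfy $\|\sP'f\|_{\cH^1}=o(\|\sP f\|_{L^2})$, which gives the bound.
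\end{proof}

\begin{lem}\label{l62}
For $l=1$ and $\tau_\e=-\omega_\perp(q)$, the matrix $\cK$ has the eigenvalue
\[
\gamma_0=\frac{|\bk-q|\,|P_q\ua|}{2\sqrt{\omega_\perp(q)\,\omega_\ell(\bk-q)}}>0 .
\]
\end{lem}

\begin{proof}
A mode of harmonic $j$ can lie in the range of $\sP$ only if its limiting frequency, at the wave vector $j\bk+q$, equals $j\omega+\omega_\perp(q)$. We examine four harmonics, using \eqref{raman} and $q\ne0,\bk$.

For $j=0$, this selects exactly the branch $(\perp,+)$. For $j=-1$, the required value is $-\omega_\ell(\bk-q)$, which selects exactly the branch $(\ell,-)$. For $j=1$ there is no such mode, since $\omega_\perp(\bk+q)<\omega+\omega_\perp(q)$. For $j=-2$ there is none either, since
\[
\omega_\ell(2\bk-q)<\omega+\omega_\ell(\bk-q)=2\omega-\omega_\perp(q)<\omega_\perp(2\bk-q).
\]
The first inequality holds because $\omega_\ell$ is $1$-Lipschitz and $k<\omega$, and the second because $\omega_\perp$ is strictly convex.

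By \eqref{freq}, the eigenvalues of the three selected modes are $i\tau_\e+O(\e^2)$. So these modes lie in the range of $\sP$, and the first term in \eqref{K} vanishes on them in the limit. As $\cM$ couples only neighbouring harmonics, they span an invariant subspace of $\cK$. By \eqref{Q}, the map $f\mapsto2Q(\e^{-1}\uu,f)$ is self-adjoint in $L^2$. The restriction of $\cK$ to this subspace is therefore
\[
\begin{pmatrix}0&-i\omega_\perp(q)\,g\\ i\omega_\ell(\bk-q)\,g^*&0\end{pmatrix},\qquad g\in\CC^2 .
\]
The components of $g$ are the numbers $\nu_\ell\,\ua\cdot\bar v_\perp$. Here $\nu_\ell$ is the density of the limiting unit Langmuir mode, and $v_\perp$ is the velocity of one of the two limiting unit transverse modes.

By \eqref{tr}, the two vectors $v_\perp$ form an orthogonal basis of $q^\perp$, and $|v_\perp|^2=1/(2\omega_\perp^2)$. For $\e=0$, a Langmuir mode with wave vector $\kappa$ has $\mu=0$, $w=0$, $|E|=|\nu|/|\kappa|$ and $|v|=\omega_\ell|\nu|/|\kappa|$. Hence $|\nu_\ell|^2=|\bk-q|^2/(2\omega_\ell^2)$. The matrix above has the eigenvalue $\sqrt{\omega_\perp\omega_\ell}\,|g|$, which equals $\gamma_0$. Finally $P_q\ua\ne0$, because $\ua$ is not a complex multiple of a real vector.
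\end{proof}

This is the classical Raman growth rate \cite{Kr}.

\begin{proof}[Proof of Proposition~\ref{p3}]
We first note that there is $C$, independent of $l$, such that every eigenvalue $\lambda$ of $\cL_l$ satisfies
\begin{equation}\label{upper}
\re\lambda\le C\e .
\end{equation}
Indeed, if $\re\lambda>0$ and $f$ is an eigenfunction, then $e^{\lambda t+il\vartheta}f(\psi)$ satisfies \eqref{con}, by the observation following Proposition~\ref{p3}. It thus solves the linearization of \eqref{EM} at $\uu$. This linear system is $\D_tr=Lr$, perturbed by the transport terms $\underline v\cdot\nabla$ and $\e\underline w\cdot\nabla$ and by terms of order zero, all with coefficients $O(\e)$ in $C^1$. The energy estimate in $L^2(\TT^2)$ gives \eqref{upper}.

Lemmas~\ref{l61} and~\ref{l62} provide a subsequence and data $(l,\lambda_\e,f_\e)$, with $l=1$ and $\gamma=\gamma_0$, having all the required properties except possibly \eqref{res}. Given such data, apply Lemma~\ref{l61} successively for each pair $(d,d')$, with the integer $(d-d')l$ and with $\tau_\e=(d-d')\im\lambda_\e$. If $(d+d')\gamma$ is never an eigenvalue of the corresponding matrix $\cK$, then \eqref{res} holds. Otherwise, part ii) of the lemma provides new data $(l,\lambda_\e,f_\e)$, for which $\gamma$ is at least twice as large, and we start again. By \eqref{upper}, this process stops after finitely many steps.
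\end{proof}

\section{End of proofs}\label{s7}

It remains to prove Lemma~\ref{stab}. We treat the case of $\RR^3$. On $\TT^2$ the proof is the same, without the weight.

The system \eqref{EM} has the form
\[
\D_tu+\sum_j\mathsf A_j(u)\D_ju=\mathsf Du+\mathsf q(u),
\]
where $\mathsf D$ is a constant matrix and $\mathsf q$ is quadratic. Near $u=0$, all the coefficients are smooth and bounded with their derivatives, uniformly in $\e$. The positive matrix
\[
S(u)=\operatorname{diag}\big(1,\,1,\,h_e'(\nu),\,1+\nu,\,h_i'(\mu),\,1+\mu\big)
\]
symmetrizes the $\mathsf A_j$, and $S(0)\mathsf D$ is skew-symmetric. By Kato's theory of symmetric hyperbolic systems \cite{Kato}, small smooth data in the uniformly local Sobolev spaces give a unique local smooth solution. It can be continued as long as it stays small in $L^\infty$ and bounded in the uniformly local space $H^3$. For fixed $\e$, the norm of this space is equivalent to $\nn\cdot$. It is thus enough to prove that $\nn{u-u^a}\le\Theta$ on any interval $[0,t_2]\subset[0,t_1]$ on which $\nn{u-u^a}\le2\e$.

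On such an interval $u$ and $\nabla u$ are $O(\e)$ in $L^\infty$, and so is $\D_tu$ by the equation. Let $r=u-u^a$. For $|I|\le3$,
\[
\D_t\D^Ir+\sum_j\mathsf A_j(u)\D_j\D^Ir=\mathsf D\,\D^Ir+g_I-\D^If,
\]
with
\[
g_I=\D^I\Big(\mathsf q(u)-\mathsf q(u^a)-\sum_j\big(\mathsf A_j(u)-\mathsf A_j(u^a)\big)\D_ju^a\Big)-\sum_j\big[\D^I,\mathsf A_j(u)\big]\D_jr .
\]
On each unit cube $\mathcal C$, the product and commutator estimates in $H^3(\mathcal C)$ give
\[
\|g_I\|_{L^2(\mathcal C)}\le C\big(\|u^a\|_{W^{4,\infty}}+\nn r\big)\|r\|_{H^3(\mathcal C)}\le C\e\|r\|_{H^3(\mathcal C)} .
\]

Let $W=e^{-2\e\langle\mathbf x-\mathbf x_0\rangle}$ and
\[
\mathcal I(t)=\sum_{|I|\le3}\int W\,S(u)\D^Ir\cdot\D^Ir\,d\mathbf x .
\]
The weight $W$ is comparable to a constant on each unit cube, and $|\nabla W|\le2\e W$. The matrices $\D_tS(u)$ and $\D_j(S\mathsf A_j)(u)$, and the symmetric part of $S(u)\mathsf D$, are $O(\e)$. An integration by parts therefore gives
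\[
\frac{d\mathcal I}{dt}\le C\e\,\mathcal I+C\,\mathcal I^{1/2}\nn f,
\]
with $C$ depending only on $K_1$ and on the fixed parameters. Gronwall's lemma, followed by a supremum over $\mathbf x_0$, yields $\nn r\le\Theta$ if $C_0$ is large enough. This proves Lemma~\ref{stab}, and completes the proofs of Theorems~\ref{main} and~\ref{sharp}. \qed

\end{document}
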